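\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\cA{{\cal A}} \def\cO{{\cal O}} \def\cD{{\cal D}} \def\cT{{\cal T}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem*{mainthm}{Main theorem}
\newtheorem*{maincoro}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\title{Density of surface diffeomorphisms\\ with large centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A diffeomorphism of a closed connected surface is a $C^1$-limit of diffeomorphisms with uncountable centralizer if and only if it is not Anosov. In particular, on every surface other than the torus, uncountable centralizers are dense in the whole space of $C^1$-diffeomorphisms. In higher dimension, the same mechanism produces large centralizers densely in open sets of Morse-Smale diffeomorphisms.
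\end{abstract}

\section*{Introduction}

Let $M$ be a closed connected manifold. The symmetries of $f\in\Diff^1(M)$ form its \emph{centralizer}
$$C(f)=\{g\in\Diff^1(M):\ fg=gf\}.$$
This group is called \emph{trivial} when it consists of the powers of $f$. We write $\cT(M)$ for the set of diffeomorphisms with trivial centralizer. At the other extreme, if $f$ preserves a $C^1$ vector field which is not identically zero, then $C(f)$ contains a flow and is uncountable.

Smale \cite{Sm} asked how common trivial centralizers are. Bonatti, Crovisier and Wilkinson \cite{BCW} proved that $\cT(M)$ is residual. Together with Vago \cite{BCVW}, they showed that it never contains a dense open set: there are a non-empty open set $\cO\subset\Diff^1(M)$ and a dense subset $\cD\subset\cO$ whose elements have uncountable centralizer. On a surface, their set $\cO$ is very special. It consists of Morse-Smale diffeomorphisms with no heteroclinic orbit between saddles and with non-real eigenvalues at every sink and source. It is natural to ask how large $\cO$ can be. This is closely tied to the following problem.

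\begin{ques}[\cite{BCW,BF}]\label{q.interior}
What is the interior of $\cT(M)$? For which manifolds is it non-empty?
\end{ques}

The interior is empty for the circle \cite{BCVW}. Bakker and Fisher \cite{BF} showed that it is non-empty for $\TT^2$, $\TT^3$ and $\TT^4$, using Anosov diffeomorphisms. We determine the largest possible set $\cO$ on every surface.

\begin{mainthm}
Let $S$ be a closed connected surface. For $f\in\Diff^1(S)$, the following are equivalent:
\begin{enumerate}
\item $f$ is not an Anosov diffeomorphism;
\item $f$ is a $C^1$-limit of diffeomorphisms with uncountable centralizer;
\item $f$ is a $C^1$-limit of diffeomorphisms which preserve a non-zero $C^1$ vector field.
\end{enumerate}
\end{mainthm}

The torus is the only surface carrying Anosov diffeomorphisms \cite{F1,Ne}. With \cite{BF}, this settles the second part of Question~\ref{q.interior} in dimension two.

\begin{maincoro}
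If $S\neq\TT^2$, the diffeomorphisms with uncountable centralizer are dense in $\Diff^1(S)$. Hence $\cT(S)$ has non-empty interior if and only if $S=\TT^2$.
\end{maincoro}

The diffeomorphisms and symmetries of \cite{BCVW} are $C^\infty$, whereas ours are only $C^1$. This cannot be avoided in a global statement: on the sphere there is a non-empty open set in which every $C^2$ diffeomorphism has countable centralizer (Remark~\ref{r.regularity}). The Main theorem also fails in dimension three (Remark~\ref{r.three}).

We do not determine the largest set $\cO$ in dimension $d\geq3$, but our method gives new examples there. Those of \cite{BCVW} come from wild dynamics, and their symmetries are supported in small periodic islands. Question~4 of that paper asks whether, for every $\eps>0$, there is a dense open set on which each symmetry is $\eps$-close to the identity, up to a power of $f$. The next result shows that wildness is unnecessary, and that the answer is negative on every $3$-manifold.

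\begin{theo}\label{t.MS}
On any closed manifold $M$ of dimension $d\geq3$ there are a non-empty open set $\cO\subset\Diff^1(M)$ of Morse-Smale diffeomorphisms and a dense subset $\cD\subset\cO$ whose elements preserve a non-zero $C^1$ vector field.

If $d=3$, one can also arrange that, for some $\eps_0>0$, every $f\in\cD$ has a symmetry $g\in C(f)$ with $d_{C^0}(g\circ f^n,\mathrm{Id})>\eps_0$ for all $n\in\ZZ$.
\end{theo}

Let us describe the proof of the Main theorem. A vector field tangent to the most contracted direction of an attractor has uniformly Lipschitz forward iterates. We use this to build an action of the affine group of the line by bi-Lipschitz maps commuting with $f$. Composing $f$ with small dilations of this action slows down the translations until they become $C^1$ (Section~\ref{s.lipschitz}). The idea of conjugating a symmetry slowly towards the identity, along successive fundamental domains, is due in dimension one to Farinelli \cite{Fa} and to Bonatti and Farinelli \cite{BFa}.

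When $f$ has no dominated splitting, an argument of Ma\~n\'e \cite{M2} lets us match the direction coming from a repeller with the direction going to an attractor. The action is then carried by a wandering domain (Section~\ref{s.wandering}). When $f$ has a dominated splitting this matching is impossible, and we use infinite strips in the basin of a source instead (Section~\ref{s.strip}).

The first construction needs many orbits going from a hyperbolic repeller to a hyperbolic attractor. For generic diffeomorphisms with finitely many sinks and sources, they are provided by the work of Ara\'ujo; see \cite[Theorem 3.1.1]{Po} and \cite{AM}. In general they would be provided by Smale's conjecture on the density of Axiom~A, for which Shinohara has announced a proposed proof \cite{Sh}. We do not use that announcement. The auxiliary fact that we need is proved in Section~\ref{s.capture}. Section~\ref{s.end} completes the proof of the Main theorem, and Section~\ref{s.higher} proves Theorem~\ref{t.MS}.

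\section{From Lipschitz symmetries to $C^1$ symmetries}\label{s.lipschitz}

\subsection{Notation and elementary perturbations}

We fix a Riemannian metric on $M$. The conorm of a linear isomorphism is $m(A)=\|A^{-1}\|^{-1}$. The flow of a vector field $X$ is denoted by $X^s$, and we put $|X|_1(p)=|X(p)|+\|\nabla X(p)\|$.

A \emph{trapping region} is an open set $U$ with $f(\overline U)\subset U$. Its \emph{basin} is $\bigcup_n f^{-n}(U)$. A \emph{hyperbolic attractor} is a transitive hyperbolic set which is the maximal invariant set of a trapping region. Sinks are included. Repellers are the attractors of $f^{-1}$. In a dominated splitting $E\oplus F$, the bundle $E$ is the less expanded one.

Throughout, $K$ is a strict upper bound for $\|Df^{\pm1}\|$. The constants implicit in $O(\cdot)$ depend only on $M$ and $K$, and $\eps$ is small in terms of these data. We use two classical perturbations.

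\begin{itemize}
\item[(P1)] If $r,\theta$ are small and $d(p,q)\leq\theta r$, there is a diffeomorphism supported in $B(p,r)$ and $O(\theta)$-close to the identity which sends $q$ to $p$. The same bound holds for a finite composition of such maps with disjoint supports.

\item[(P2)] (Franks' lemma \cite{F2}.) Let $P$ be a finite set, and let $A_p\colon T_pM\to T_{f(p)}M$ be $\eps$-close to $Df(p)$ for $p\in P$. There is a diffeomorphism $O(\eps)$-close to $f$ which equals $\exp_{f(p)}\circ A_p\circ\exp_p^{-1}$ near each $p\in P$, and equals $f$ outside a prescribed neighborhood of $P$. It is smooth if $f$ is.
\end{itemize}

\subsection{Slowing down an invariant vector field}

We start with a well-known action of the affine group on the interval.

\begin{lemm}\label{l.affine}
There are $C^1$ functions $\alpha,\beta$ on $\RR$, vanishing outside $(-1,1)$, with $\alpha>0$ on $(-1,1)$, such that $X=\alpha\,\partial_y$ and $Y=\beta\,\partial_y$ satisfy $(Y^s)_*X=e^{-s}X$.
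\end{lemm}

\begin{proof}
Take $\beta(y)=-y\,b(y)$, where $b$ is smooth, positive on $(-1,1)$, zero elsewhere, and equal to $1$ near $0$. There is an increasing diffeomorphism $z\colon(-1,1)\to\RR$ sending $Y$ to $-z\,\partial_z$. Let $X$ be the pull-back of $\partial_z$. For $0<|y|<1$ we have $\alpha=-\beta/z$ and $\alpha'=-(1+\beta')/z$. Both tend to $0$ at $\pm1$.
\end{proof}

By an affine change of variable, this model can be placed in any interval.

\begin{prop}\label{p.slow}
Let $f\in\Diff^1(M)$ and let $\Sigma$ be an invariant open set. Let $X,Y$ be $f$-invariant $C^1$ vector fields on $\Sigma$, with $Y$ complete and $(Y^s)_*X=e^{-s}X$. Let $t\colon\Sigma\to\RR$ be a $C^1$ function with $dt(X)=dt(Y)=0$. Assume that:
\begin{itemize}
\item[(a)] $|X|_1$ and $|Y|_1$ are bounded;
\item[(b)] along any sequence in the union of the supports of $X$ and $Y$ which leaves every compact subset of $\Sigma$,
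$$t\to+\infty,\qquad t\circ f-t\to0,\qquad (|X|+|Y|)\,\|dt\|\to0.$$
\end{itemize}
Then for $\delta>0$ the field $X_\delta=e^{-\delta t}X$, extended by zero, is $C^1$ on $M$. It is preserved by a diffeomorphism $f_\delta$, and $f_\delta\to f$ in $\Diff^1(M)$ as $\delta\to0$.
\end{prop}

\begin{proof}
Put $\tau=t\circ f-t$. Since $Y$ is invariant,
$$|Y|\,\|d(t\circ f)\|\leq K^2\,(|Y|\,\|dt\|)\circ f.$$
So (a) and (b) imply that $|X_\delta|_1$ and $|\tau Y|_1$ tend to $0$ at the boundary of $\Sigma$. Both fields therefore extend by zero to $C^1$ vector fields on $M$.

Let $\Phi$ be the time-$\delta$ map of $\tau Y$ and put $f_\delta=f\circ\Phi$. Then $f_\delta\to f$. The functions $t\circ f$ and $\tau$ are constant along $X$ and along $Y$. Hence on $\Sigma$ we have $\Phi(p)=Y^{\delta\tau(p)}(p)$ and $D\Phi\cdot X=e^{-\delta\tau}X\circ\Phi$, and also $t\circ f_\delta=t\circ f$. It follows that
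$$Df_\delta\cdot X_\delta=e^{-\delta(t+\tau)}\,X\circ f_\delta=X_\delta\circ f_\delta.\qedhere$$
\end{proof}

\subsection{Tame line fields}

\begin{defi}
Let $f$ be a $C^\infty$ diffeomorphism. A $C^1$ line field $E$ on an open set is \emph{forward tame} if, for every $C^1$ vector field $X$ tangent to $E$ and compactly supported in this set, the fields $f^n_*X$, $n\geq0$, are bounded in the $C^1$ norm. It is \emph{backward tame} if it is forward tame for $f^{-1}$.
\end{defi}

\begin{rema}\label{r.linear}
Suppose that the return map near a sink is a linear map $A$ in a smooth chart. Let $E^{ss}$ be an invariant subspace such that $\|A^n|_{E^{ss}}\|\,\|A^{-n}\|$ is bounded for $n\geq0$. It extends to a smooth invariant bundle on the basin. Every $C^1$ line field contained in this bundle is forward tame, since the derivative of $A^n_*X$ is $A^n\,DX\,A^{-n}$. On a surface, if $A$ has non-real eigenvalues, this applies to all $C^1$ line fields in the basin.
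\end{rema}

\begin{lemm}\label{l.stable}
Let $f$ be a $C^\infty$ surface diffeomorphism. Consider a trapping region whose maximal invariant set $\Lambda$ has a dominated splitting $E\oplus F$, with $E$ uniformly contracted. Then $E$ extends to an invariant $C^1$ line field on the basin. For each compact subset $D$ of the basin there is $C>0$ such that, for $p\in D$ and $n\geq0$,
\begin{equation}\label{e.stable}
\|Df^n|_{E(p)}\|\leq C\,m(Df^n(p)),\qquad |f^n_*X|_1(f^n(p))\leq C\,|X|_1(p).
\end{equation}
Here $X$ is any $C^1$ vector field defined near $p$ and tangent to $E$. In particular $E$ is forward tame.
\end{lemm}

\begin{proof}
We may assume that $f(D)\subset D$. Extend a thin cone field around $F$ to a neighborhood of $\Lambda$. Define $E(p)$ as the only line whose forward iterates never enter this cone field. Put $\lambda_n=\|Df^n|_E\|$. The usual cone argument shows that $\lambda_n$ decays exponentially on $D$, and gives the first inequality.

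The projective action of $Df^{-n}$ has derivative $\lambda_n^2/|\det Df^n|$ at $E$. This is at most a constant times $\lambda_n/\|Df^n\|$. Its product with the expansion $\|Df^n\|$ of the base is less than $1$ for large $n$. This is the hypothesis of the $C^1$ section theorem \cite[Chapter 3]{HPS}, so $E$ is $C^1$.

Write $X=ae$, where $e$ denotes a local unit section of $E$. Then $f^n_*X=\pm\big((a\lambda_n)\circ f^{-n}\big)e$. The differential of the coefficient at $f^n(p)$ is
$$\lambda_n\,da\circ Df^{-n}+a\lambda_n\sum_{k=0}^{n-1}d\log\lambda_1(f^k(p))\circ Df^{-(n-k)}.$$
The first inequality gives $\|Df^{-(n-k)}(f^n(p))\|\leq C\lambda_k(p)/\lambda_n(p)$. Since $\sum_k\lambda_k$ and $\nabla e$ are bounded on $D$, the second inequality follows.
\end{proof}

\section{Symmetries carried by a wandering domain}\label{s.wandering}

\subsection{Flexible points}

\begin{defi}
An \emph{$\eps$-chain} along $p,f(p),\dots,f^n(p)$ is a sequence of non-zero vectors $v_k\in T_{f^k(p)}M$ with $|v_{k+1}-Df\,v_k|<\eps|Df\,v_k|$. It \emph{joins} the lines $\RR v_0$ and $\RR v_n$.

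The point $p$ is \emph{$(\eps,n)$-flexible} if every line at $p$ is joined to every line at $f^n(p)$ by an $\eps$-chain. It is \emph{$\eps$-flexible} if this holds for some $n\geq1$.
\end{defi}

By compactness of the set of pairs of lines, being $(\eps,n)$-flexible is an open condition on $(f,p)$. For an $\eps$-chain there are linear maps $A_k$, $K\eps$-close to $Df(f^k(p))$, with $A_kv_k=v_{k+1}$. The next lemma is a form of Ma\~n\'e's argument \cite{M2}.

\begin{lemm}\label{l.mane}
On a surface, a compact invariant set with no $\eps$-flexible point has a dominated splitting.
\end{lemm}

\begin{proof}
Fix $p$ in the set. For each $n$ there are lines $F^{(n)},E^{(n)}$ at $p$ such that no $\eps$-chain joins $Df^{-n}F^{(n)}$ to $Df^nE^{(n)}$. Pass to limits $F,E$ along a subsequence, and write $F_k=Df^kF$, $E_k=Df^kE$. For $k<l$, no $\eps$-chain joins $F_k$ to $E_l$. Indeed such a chain would persist for nearby lines, and could be prolonged by true orbits of $Df$.

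Chains of length one show that the sine of the angle between $E_k$ and $F_k$ is at least $\eps$. So the $E_k$-component of a vector $v$ has norm at most $|v|/\eps$. Take unit vectors $e\in E_k$ and $u\in F_k$. The vector $Df^{-1}u$, followed by
$$v_j=Df^ju+\tfrac\eps2\big(1+\tfrac{\eps^2}2\big)^jDf^je,\qquad j\geq0,$$
is then an $\eps$-chain starting in $F_{k-1}$.

Let $N$ be large in terms of $\eps$. If $|Df^Ne|\geq\frac12|Df^Nu|$, we can replace $v_N$ by the $E_{k+N}$-component of $Df\,v_{N-1}$, and we get a forbidden chain. Thus every orbit in the set is dominated, with the same time $N$ and the same bound on the angle. This proves the lemma.
\end{proof}

\subsection{Joining two tame line fields}

\begin{prop}\label{p.local}
Let $f$ be a $C^\infty$ diffeomorphism of $M$. Assume that $p$ has an open neighborhood $U$ whose iterates are pairwise disjoint. Let $F$ be a backward tame line field near $p$, and $E$ a forward tame line field near $f^n(p)$, where $n\geq1$. If an $\eps$-chain joins $F(p)$ to $E(f^n(p))$, then some diffeomorphism $O(\eps)$-close to $f$ preserves a non-zero $C^1$ vector field.
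\end{prop}

\begin{proof}
Apply (P2) at $p,\dots,f^{n-1}(p)$, inside the corresponding iterates of $U$. We get a smooth $g_0$ with $Dg_0^n\,F(p)=E(f^n(p))$.

Choose $C^1$ vector fields spanning $F$ and $E$. Let $\kappa_-$ and $\kappa_+$ be flow boxes for them, defined near $0\in\RR^{d-1}\times\RR$ and centered at $p$ and $f^n(p)$. We may scale the fields and choose the transversals so that
$$D\kappa_+(0)=Dg_0^n(p)\,D\kappa_-(0).$$
These charts are only $C^1$. However, they send $\partial_y$ to $C^1$ vector fields. So they send $a\,\partial_y$ to a $C^1$ vector field whenever $a$ is a $C^1$ function.

The germs $g_0$ and $\kappa_+\kappa_-^{-1}g_0^{-(n-1)}$ have the same $1$-jet at $f^{n-1}(p)$. An arbitrarily $C^1$-small change of $g_0$ near this point gives a diffeomorphism $g$ with $g^n\circ\kappa_-=\kappa_+$ near $0$.

In a small neighborhood of $0$ consider
$$X_0=\chi_1(x)\alpha(y)\partial_y,\qquad Y_0=\chi_2(x)\beta(y)\partial_y.$$
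Here $(\alpha,\beta)$ is the model of Lemma~\ref{l.affine} in a small interval, and $\chi_1,\chi_2$ are bump functions with $\chi_2=1$ on the support of $\chi_1$. Then $(Y_0^s)_*X_0=e^{-s}X_0$. Push these fields forward by all the maps $g^k\circ\kappa_-$. This gives $g$-invariant fields $X,Y$ on $\Sigma=\bigcup_kf^k(U)$.

They are $C^1$ on $f^k(U)$ for $0\leq k<n$, since $g^k$ is smooth near $p$. They are $C^1$ on $f^n(U)$, where they are the images of $X_0,Y_0$ by $\kappa_+$. Their remaining iterates are iterates under $f$, and tameness bounds these in the $C^1$ norm. Now apply Proposition~\ref{p.slow} to $g$, with $t=\log(1+|k|)$ on $f^k(U)$.
\end{proof}

\section{Symmetries carried by the basin of a source}\label{s.strip}

This section treats the dominated case.

\begin{prop}\label{p.strip}
Assume that $f\in\Diff^1(S)$ has a dominated splitting $TS=E\oplus F$, a hyperbolic chain recurrent set, and a source. Then $f$ is a limit of diffeomorphisms which preserve a non-zero $C^1$ vector field.
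\end{prop}

In the proof, $C$ denotes various constants depending on the prepared map.

\subsection{Preparation of the diffeomorphism}

The hypotheses are open. We may therefore assume that $f$ is $C^\infty$ and that $f^\pi$ is linear near a source $s$ of period $\pi$. The unstable manifold of the point $s$ is then smoothly identified with $\RR^2$, so that
$$f^\pi(x,y)=(\mu x,\lambda y),\qquad 1<|\lambda|<|\mu|.$$
The line $F(s)$ is horizontal. Backward iterates of a non-horizontal line tend to the vertical. Since $F$ is continuous and invariant, it is horizontal on all of $\RR^2$. So $E$ is spanned by a field
$$e=\partial_y+\sigma(x,y)\,\partial_x,\qquad\text{with}\quad \sigma(\mu x,\lambda y)=\tfrac\mu\lambda\,\sigma(x,y).$$

Remove from $S$ small closed repelling neighborhoods of the finitely many sources. What is left is a trapping region, whose basin is the complement of the sources. Every ergodic measure in this region lives on a basic set which is not a source, so its exponent along $E$ is negative. Hence $E$ is uniformly contracted on the maximal invariant set, and Lemma~\ref{l.stable} applies. By domination, the line field that it provides is the bundle $E$. In particular $\sigma$ is $C^1$ outside $0$, and \eqref{e.stable} holds on
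$$D=\{1\leq\max(|x|,|y|)\leq|\mu|\}.$$
This compact set meets every $f^\pi$-orbit in $\RR^2\setminus\{0\}$.

Consider the strip $\Sigma_0=\RR\times(1,|\lambda|)$. Its iterates under $f$ are pairwise disjoint; let $\Sigma$ be their union. For $p=(x,y)$ in the closed strip, let $j\geq0$ be the smallest integer with $|x|<|\mu|^{j+1}$. Then
\begin{equation}\label{e.j}
p=f^{\pi j}(q)\quad\text{with } q\in D.
\end{equation}
We get $\partial_x\sigma(p)=\lambda^{-j}\partial_x\sigma(q)$, which is bounded. So every integral curve of $e$ in the strip crosses it completely. Let $u(p)$ be the abscissa at which the curve through $p$ meets $\{y=1\}$. The function $u$ is $C^1$. By Gronwall's lemma, $\partial_xu$ and $(1+|u|)/(1+|x|)$ lie between two positive constants.

\subsection{The vector fields}

Place the model of Lemma~\ref{l.affine} in a compact subinterval of $(1,|\lambda|)$. Put $X=\alpha(y)e$ and $Y=\beta(y)e$ on $\Sigma_0$, and extend them to $\Sigma$ by invariance. In the coordinates $(u,y)$ we have $e=\partial_y$. Hence $Y$ is complete and $(Y^s)_*X=e^{-s}X$.

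\begin{lemm}\label{l.bounded}
The functions $|X|_1$ and $|Y|_1$ are bounded on $\Sigma$.
\end{lemm}

\begin{proof}
It suffices to work in $\Sigma\cap\RR^2$. There $X=\tilde\alpha(y)e$, with $\tilde\alpha(\lambda y)=\lambda\tilde\alpha(y)$. Thus $\tilde\alpha'$ is bounded and $|\tilde\alpha(y)|\leq C|y|$. So $|X|_1$ is bounded on $\Sigma\cap D$. By \eqref{e.stable} it is bounded on the forward iterates of this set.

The backward iterates under $f^\pi$ stay in a compact part of $\RR^2$. The vertical component of $X$ does not depend on $x$, so the matrix $DX$ is upper triangular. Passing from a point to its image by $f^{-\pi n}$ leaves the diagonal entries unchanged, and multiplies the remaining entry by $(\lambda/\mu)^n$. This gives the bound for $X$. The proof for $Y$ is the same.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.strip}}

The strips are not compact, so the function $t$ must also tend to infinity along each of them. Put $\ell=\frac12\log(1+u^2)$ on $\Sigma_0$, and $\gamma=\log|\lambda|/\log|\mu|$.

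\begin{lemm}\label{l.decay}
On $\Sigma_0$ we have $(|X|+|Y|)\,\|d\ell\|\leq Ce^{-\gamma\ell}$.
\end{lemm}

\begin{proof}
Write $p$ as in \eqref{e.j}. Then $|\ell(p)-j\log|\mu||\leq C$. At $q$, the function $u\circ f^{\pi j}$ has derivative zero along $e$, and derivative at most $C|\mu|^j$ in absolute value along $\partial_x$. Hence $\|d(\ell\circ f^{\pi j})(q)\|\leq C$, and
$$\|d\ell(p)\|\leq C/m(Df^{\pi j}(q)).$$
On the other hand $|X(q)|+|Y(q)|\leq C|\lambda|^{-j}$. By \eqref{e.stable},
$$|X(p)|+|Y(p)|\leq C|\lambda|^{-j}\,m(Df^{\pi j}(q)).$$
The product of the two bounds is $C|\lambda|^{-j}\leq C'e^{-\gamma\ell(p)}$.
\end{proof}

Let $c=2\log K/\gamma$. For $p\in\Sigma_0$ and $n\in\ZZ$ define
$$t(f^n(p))=\log R(n,\ell(p)),\qquad R(n,\ell)=\sqrt{1+n^2+\max(0,\ell-c|n|)^2}.$$
This function is $C^1$ and constant along $E$. Along a sequence as in Proposition~\ref{p.slow}(b), $|n|+\ell$ tends to infinity, and so does $R$. Since $R$ is Lipschitz in $n$, we get $t\circ f-t\to0$.

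Finally, $dt$ vanishes at $f^n(p)$ unless $\ell(p)>c|n|$. In that case Lemma~\ref{l.decay} gives, at $f^n(p)$,
$$(|X|+|Y|)\,\|dt\|\leq K^{2|n|}\,Ce^{-\gamma\ell(p)}/R\leq C/R.$$
With Lemma~\ref{l.bounded}, all the hypotheses of Proposition~\ref{p.slow} hold. This proves Proposition~\ref{p.strip}.\qed

\section{Orbits going to a hyperbolic attractor}\label{s.capture}

To apply Proposition~\ref{p.local} at a flexible point, we need the following fact.

\begin{prop}\label{p.basins}
For $f$ in a residual subset of $\Diff^1(S)$, the union of the basins of the hyperbolic attractors is dense in $S$.
\end{prop}

We deduce it from a perturbation result. Put $\varphi=\log|\det Df|$.

\begin{prop}\label{p.capture}
Let $f\in\Diff^1(S)$ and $x\in S$. Assume that:
\begin{enumerate}
\item $\limsup_n\frac1n\sum_{j<n}\varphi(f^j(x))<\eps/2$;
\item there is a non-periodic point $a\in\omega(x)$ such that $\omega(a)$ contains an $\eps$-flexible point.
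\end{enumerate}
Then, for any neighborhood $W$ of $x$, some diffeomorphism $O(\sqrt\eps)$-close to $f$ has a sink whose basin meets $W$.
\end{prop}

\subsection{Reduction to Proposition~\ref{p.capture}}

A $C^1$-generic surface diffeomorphism has the following properties; see also the monograph \cite{Cr}.
\begin{itemize}
\item[(G1)] Its periodic orbits are hyperbolic (Kupka-Smale).
\item[(G2)] The chain recurrence class of a periodic point $p$ is its homoclinic class $H(p)$ \cite{BC}. The closure of the stable manifold of the orbit of $p$ is Lyapunov stable for $f^{-1}$ \cite{CMP}. So this closure contains every point whose $\omega$-limit set meets $H(p)$.
\item[(G3)] For a residual set of points, the $\omega$-limit set is a chain recurrence class with arbitrarily small trapping neighborhoods \cite{MP,BC}.
\item[(G4)] A compact invariant subset of the chain recurrent set which has a dominated splitting is hyperbolic. This is the generic form of the theorem of Pujals and Sambarino \cite{PS,ABCD}.
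\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p.basins}]
Fix a non-empty open set $W$. The property that $W$ meets the basin of a hyperbolic attractor is open in $\Diff^1(S)$. By Baire's theorem, it suffices to show that it is dense. Take $f$ satisfying (G1)--(G4) for which it fails, and fix $\eps>0$. We will find a point of $W$ to which Proposition~\ref{p.capture} applies.

Let $\Lambda_\eps$ be the set of chain recurrent points whose orbit contains no $\eps$-flexible point. It is compact and invariant, and it is hyperbolic by Lemma~\ref{l.mane} and (G4). Nearby points of $\Lambda_\eps$ lie in the same chain recurrence class, as one sees from their local invariant manifolds. So only finitely many classes are contained in $\Lambda_\eps$.

Choose a point of $W$ as in (G3). Its $\omega$-limit set is not one of these classes, since it would then be a hyperbolic attractor. It therefore has a trapping neighborhood disjoint from all of them. After shrinking $W$, for every $x\in W$ the class containing $\omega(x)$ has an $\eps$-flexible point.

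The set where $|\det Df^n|>e^{\delta n}$ has area at most $e^{-\delta n}\,\mathrm{area}(S)$. By the Borel-Cantelli lemma, the upper Birkhoff average of $\varphi$ is non-positive almost everywhere. Choose such a point $x\in W$ outside the stable manifolds of the saddles and sources, which form a null set. Then $\omega(x)$ is not a periodic orbit and contains no sink or source. It carries an ergodic measure $\mu$ with $\int\varphi\,d\mu\leq0$.

\medskip
\noindent\textbf{Case a: the support of $\mu$ contains an $\eps$-flexible point.}
If $\mu$ is not periodic, let $a$ be a $\mu$-typical point. If $\mu$ is carried by a saddle, then $\omega(x)$ contains a non-periodic point $a$ of its stable manifold. In both cases Proposition~\ref{p.capture} applies to $x$.

\medskip
\noindent\textbf{Case b: the support of $\mu$ lies in $\Lambda_\eps$.}
By shadowing, the class containing $\omega(x)$ has a saddle $p$ on whose orbit the average of $\varphi$ is less than $\eps/2$. By (G2) this class is $H(p)$. Also by (G2), we may choose $p$ in its orbit so that $W^s(p)$ meets $W$.

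Flexibility is open, so some transverse homoclinic point of the orbit of $p$ is $\eps$-flexible. Take a transitive horseshoe containing this point and $p$. In the horseshoe, choose $a$ close to $p$ whose forward itinerary contains all admissible words, separated by much longer repetitions of the word of $p$. Then $\omega(a)$ is the whole horseshoe, and $a$ has the same Birkhoff averages as $p$. If $a$ is close enough to $p$, then $W^s(a)$ meets $W$. Proposition~\ref{p.capture} applies to any point of this intersection.
\end{proof}

\subsection{Closing an orbit while keeping its beginning}

We now assume the hypotheses of Proposition~\ref{p.capture}. Put $\Gamma=\omega(x)$. Fix an integer $\nu$ and a compact set $Z$ of $(\eps,\nu)$-flexible points whose interior meets $\omega(a)$.

\begin{lemm}\label{l.lasso}
For every $\eta>0$ there are a diffeomorphism $g$ which is $\eta$-close to $f$, a periodic orbit $\Pi$ of $g$, a point $c\in\Pi\cap Z$ and an integer $i\geq1$ such that:
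\begin{enumerate}
\item $\Pi$ lies in the $\eta$-neighborhood of $\Gamma$, its period $L$ exceeds $1/\eta$, and $|\det Dg^L(c)|\leq e^{\eps L}$;
\item $d(g^i(x),c)\leq\eta\,d(c,P\setminus\{c\})$, where $P=\Pi\cup\{x,\dots,g^{i-1}(x)\}$.
\end{enumerate}
\end{lemm}

The proof adapts the tiles and shortcuts of the connecting lemma \cite{H2,BC}. We must keep track of the sign of a Birkhoff sum, and jump only inside $Z$. We first recall Pugh's algebraic lemma \cite{Pu}, with a proof of the version that we need.

\begin{lemm}\label{l.pugh}
Let $(T_n)$ be an infinite sequence of linear isomorphisms from a plane to Euclidean planes, and let $\theta>0$. There are a Euclidean norm on the source and indices $n_1<\dots<n_r$ such that every vector $w$ is a sum $w_1+\dots+w_r$ with
$$\sum_k|w_k|\leq4|w|,\qquad |T_{n_k}w_k|\leq\theta\,m(T_{n_k})\,|w|.$$
\end{lemm}

\begin{proof}
Fix any Euclidean norm. Along a subsequence, the quadratic forms $|T_n\cdot|^2/\|T_n\|^2$ converge to a non-zero form. If this form is definite, take $r$ large and $w_k=w/r$.

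Otherwise let $e_2$ span its kernel, and let $e_1$ be transverse to it. Take $b\geq2/\theta$ and any $b$ indices $n_1<\dots<n_b$. Replace $e_2$ by a very large multiple, and declare $(e_1,e_2)$ orthonormal. For $k\leq b$, the map $T_{n_k}$ then has a most contracted unit vector $u_k$ within $1/4$ of $e_1$. With this norm fixed, choose $b$ further indices far out in the subsequence, so that the corresponding vectors $u_k$ are within $1/4$ of $e_2$.

Let $U_1,U_2$ be the averages of these two groups of vectors. Any $w$ equals $a_1U_1+a_2U_2$ with $|a_1|,|a_2|\leq2|w|$. Put $w_k=a_1u_k/b$ in the first group and $w_k=a_2u_k/b$ in the second.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l.lasso}]
Any Euclidean open disk has a locally finite Whitney partition into squares $Q$, called tiles, with the following properties. If $\delta_Q$ is the diameter of $Q$, then the $6\delta_Q$-neighborhood $\hat Q$ of $Q$ lies in the disk. Each $\hat Q$ meets at most $m_0/2$ of the sets $\hat Q'$, itself included, where $m_0$ is an absolute constant.

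Choose $\zeta>0$ small in terms of $\eta$ and $\eps$. Put $A=1+2/\zeta$, and choose $\theta>0$ with $4\theta A^{m_0+1}<1$.

\medskip
\noindent\emph{The tower.}
Replacing $a$ by an iterate, we may assume that its forward orbit avoids $x$. Apply Lemma~\ref{l.pugh} to the maps $T_n=Df^n(a)$, for those $n>1/\eta$ with $f^n(a)\in\operatorname{int}Z$. Put $N=n_r$. Using $\exp_a$, identify a small disk $V$ for the resulting norm with a neighborhood of $a$, and tile it. We take $V$ so small that:
\begin{itemize}
\item the \emph{levels} $V,f(V),\dots,f^N(V)$ are pairwise disjoint and avoid $x$;
\item each $f^{n_k}(V)$ lies in $Z$, and $\varphi$ varies by less than $\eps/4$ on each level;
\item $\frac12|T_n(p-q)|\leq d(f^n(p),f^n(q))\leq2|T_n(p-q)|$ for $p,q\in V$ and $0\leq n\leq N$;
\item the levels, and the orbit of $x$ from its first visit to $V$ onwards, are $\eta$-close to $\Gamma$.
\end{itemize}
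The last condition can be met because either $x\in\Gamma$, or the time of the first visit tends to infinity as $V$ shrinks.

\medskip
\noindent\emph{A first lasso.}
By a \emph{lasso} we mean a finite set of vertices, each with a position in $S$, together with a successor map for which the whole set is the forward orbit of one vertex located at $x$. It consists of a tail and a cycle. The \emph{jump} $e(p)$ at a vertex $p$ is the maximum of $d(f(q),p)$ over its predecessors $q$; it is zero at the initial vertex. The lasso is \emph{negative} if the sum of $\varphi-3\eps/4$ over its cycle is negative.

Consider the directed graph whose nodes are the tiles, and whose edges are the segments of the orbit of $x$ between consecutive visits to $V$. Weight each edge by the Birkhoff sum of $\varphi-\eps/2$. Some tile is visited infinitely often, and the Birkhoff sums along the orbit tend to $-\infty$. So the graph has a closed walk of negative weight, and hence a simple cycle of negative weight. Join the first visited tile to this cycle by a shortest path. Add the segment from $x$ to its first visit.

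Each tile $Q$ used has one departure point $p_Q$. It has one arrival point, except for the tile where the path meets the cycle, which has two. For each arrival point $q\in Q$, write $p_Q-q=\sum w_k$ as in Lemma~\ref{l.pugh}. Connect $q$ to $f^N(p_Q)$ by the strand
$$f^n\Big(q+\sum_{n_k\leq n}w_k\Big),\qquad 0\leq n\leq N.$$
From $f^N(p_Q)$, follow the departing segment to the next arrival point. Two strands over the same tile share their last vertex. We obtain a negative lasso whose cycle is $\eta$-close to $\Gamma$.

Call a vertex \emph{marked} if it lies in one of the levels $f^{n_k}(V)$. Only marked vertices have non-zero jumps. To a marked vertex $o$ of level $n_k$ on a strand over $Q$, associate the ball $B(o,R)$ with $R=m(T_{n_k})\delta_Q/2$. This ball lies in $f^{n_k}(\hat Q)$. So it contains at most $m_0$ vertices, all of the same level. Moreover $e(o)\leq4\theta R$.

\medskip
\noindent\emph{Shortcuts.}
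We now delete vertices, without moving any, and keep the lasso negative. At every stage each marked vertex $p$ will have one of the above balls $B(o,R)$, and an integer $j\geq0$, such that
\begin{equation}\label{e.invariant}
B(o,R)\text{ contains at most }m_0-j\text{ vertices},\qquad e(p)+d(p,o)\leq4\theta A^jR.
\end{equation}
Initially $o=p$ and $j=0$.

Suppose that $p$ is marked and that another vertex $q$ satisfies $d(p,q)\leq e(p)/\zeta$. By \eqref{e.invariant} and the choice of $\theta$, both lie in the ball of $p$. In particular $q$ is marked, of the same level. Exchanging their roles if needed, we may assume that $e(q)\leq e(p)$.

We delete one of $p,q$ and redirect the arrows entering it to the other. If at most one of them is on the cycle, we keep the one which comes later in the orbit of $x$. If both are on the cycle, they cut it into two arcs $[p,q)$ and $[q,p)$. One of these has negative sum, and we keep its first vertex. We then discard all vertices which are no longer in the orbit of $x$. The new lasso is negative, and the vertices of its cycle belong to the former cycle.

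The surviving vertex $p'$ satisfies
$$e(p')+d(p',o)\leq e(p)+d(p,o)+2d(p,q)\leq4\theta A^{j+1}R.$$
The ball of $p$ has lost a vertex, so we may give $p'$ this ball and the integer $j+1$. No other jump has increased. Thus \eqref{e.invariant} is preserved.

The process stops. We then have $e(p)<\zeta\,d(p,q)$ for every marked vertex $p$ and every other vertex $q$.

Distinct vertices now have distinct positions. This is clear for marked vertices. The vertices outside the levels $1,\dots,N$ are points of the non-periodic orbit of $x$, taken at distinct times. A coincidence in any other level would propagate backwards to level $0$ or to a marked level.

\medskip
\noindent\emph{The perturbation.}
The balls $B(p,e(p)/3\zeta)$, for $e(p)>0$, are pairwise disjoint and contain no other vertex. By (P1) there is a diffeomorphism $h$, supported in these balls and $O(\zeta)$-close to the identity, with $h(f(q))=p$ whenever $q$ is the predecessor of $p$. At the vertex $c$ where the tail meets the cycle, we use the predecessor on the cycle.

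Put $g=h\circ f$. The cycle is a periodic orbit $\Pi$ of $g$, and the tail is a segment $x,\dots,g^{i-1}(x)$. The vertex $c$ has two predecessors, so $e(c)>0$. Hence $c$ is marked and belongs to $Z$. Also
$$d(g^i(x),c)\leq4e(c)\leq4\zeta\,d(c,P\setminus\{c\}).$$
The cycle passes through every level, so $L>N>1/\eta$. The bound on the determinant follows from negativity when $\zeta$ is small.
\end{proof}

\subsection{End of the proof of Proposition~\ref{p.capture}}

It remains to turn $\Pi$ into a sink which attracts a point of $W$. Related perturbations, which preserve a given piece of stable manifold, are due to Gourmelon \cite{Go}; see also \cite{Po}. Here $x$ is not yet in a stable manifold, and we guide its orbit directly.

\medskip
\noindent\emph{Constants.}
The following choices are made before $\eta$, and the constants $C_j$ do not depend on $\eta$. Fix $k$ with $(1-\eps)^k\leq\eps/4$. There is $n_0$ such that
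$$\prod_{j<n_0}m\big(Df^k(f^{jk}(y))\big)<2^{n_0}\qquad\text{for all }y\in\Gamma.$$
Otherwise $\Gamma$ would carry an ergodic measure of $f^k$ with $\int\log m(Df^k)\geq\log2$. Such a measure is carried by a source: a typical point is recurrent, and has a neighborhood which is exponentially contracted in the past. But an $\omega$-limit set containing a source is reduced to that orbit.

Consequently, for $g$ close to $f$ and any $g$-orbit close to $\Gamma$,
\begin{equation}\label{e.nosource}
\prod_{j<n}m\big(Dg^k(g^{jk}(y))\big)\leq C_02^n\qquad\text{for all }n\geq0.
\end{equation}
Choose $r_0>0$ such that $B(x,K^kr_0)\subset W$ and such that, for $g$ close to $f$,
$$d(g^{-k}(p),g^{-k}(q))\leq2\|Dg^{-k}(p)\|\,d(p,q)\qquad\text{whenever }d(p,q)\leq r_0.$$
Now apply Lemma~\ref{l.lasso} with $\eta$ very small, and write $c_n=g^n(c)$. The point $c$ is $(\eps,\nu)$-flexible for $g$.

\medskip
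\noindent\emph{Creating the sink.}
Let $G=Dg^{L-\nu}(c_\nu)$. Choose a unit vector $w$ with $|Gw|=|\det G|^{1/2}$. By flexibility, we can change the derivatives at $c_0,\dots,c_{\nu-1}$ by $O(\eps)$ so that their product sends $Gw$ into $\RR w$. The new product at the period has a real eigenvalue whose modulus is $|\det G|^{1/2}$, up to a factor bounded in terms of $K$ and $\nu$. By the determinant, the same holds for the other eigenvalue.

Multiply all $L$ derivatives by $1-\eps$. Both eigenvalues then have modulus at most $C_1e^{-\eps L/2}<1/10$. By (P2) these derivatives are realized by a diffeomorphism $g_1$ which is $O(\eps)$-close to $f$, equal to $g$ on $P$, and linear near $\Pi$ in exponential charts. We fix an invariant family of eigenlines along the sink $\Pi$.

If $\Pi$ meets $W$, we are done. Assume that it does not. Then $v_0=\exp_c^{-1}(g^i(x))$ is non-zero.

\medskip
\noindent\emph{A strongly contracted chain.}
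Let $H>\nu$ be an integer with $H-\nu$ divisible by $k$. Cut $[\nu,H]$ into blocks of length $k$. Start with a non-zero vector $v_H$ in the eigenline at $c_H$, and go backwards block by block.

Given $v_{n+k}$, put $B=Dg^k(c_n)$, and let $u$ be a unit vector most expanded by $B^{-1}$. For one choice of sign, $v'=v_{n+k}\pm\eps|v_{n+k}|u$ satisfies $|B^{-1}v'|\geq\eps|v_{n+k}|/m(B)$. Define
$$v_n=(1-\eps)^{-k}B^{-1}v',\qquad v_{n+j}=(1-\eps)^jDg^j\,v_n\quad(0<j<k).$$
By the choice of $k$,
\begin{equation}\label{e.block}
|v_{n+k}|\leq\tfrac14\,m(Dg^k(c_n))\,|v_n|.
\end{equation}
By flexibility, an $\eps$-chain starting at $v_0$ ends in $\RR v_\nu$. Multiplying $v_\nu,\dots,v_H$ by a common scalar, we obtain a $3\eps$-chain $v_0,\dots,v_H$ for $g$. Each step changes the norm by a factor at most $2K$. By \eqref{e.nosource} and \eqref{e.block},
\begin{equation}\label{e.decay}
|v_{n'}|\leq C_2\,2^{-(n'-n)/k}|v_n|\qquad\text{for }0\leq n\leq n'\leq H,
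\end{equation}
where $C_2$ does not depend on $H$. In particular $|v_n|\leq C_3\eta$, and $|v_{n'}|\leq|v_n|/10$ when $n'\geq n+L$.

\medskip
\noindent\emph{The chain stays away from $P$.}
Put $s_n=d(c_n,P\setminus\{c_n\})$. Suppose that $s_n<r_0$, and let $q\in P$ realize this distance. Since $\Pi$ avoids $W$, the point $q$ is not one of $x,\dots,g^{k-1}(x)$. So its first $k$ preimages belong to $P$. This gives, for all $n$,
$$s_{n+1}\geq\min(r_0,\ s_n/K),\qquad s_{n+k}\geq\min\big(r_0,\ \tfrac12m(Dg^k(c_n))\,s_n\big).$$
Consider the quantity $\max(|v_n|/s_n,\ C_3\eta/r_0)$. It grows by a factor at most $2K^2$ in one step. By \eqref{e.block}, it does not grow from the beginning of a block to its end. Since $|v_0|\leq\eta s_0$, we conclude that
$$|v_n|\leq C_4\eta\,s_n\leq s_n/10\qquad\text{for }0\leq n\leq H.$$

Put $z_n=\exp_{c_n}(v_n)$ and $B_n=B(z_n,|v_n|/4)$, so that $B_n\subset B(c_n,s_n/8)$. These balls avoid $P$. They are pairwise disjoint: this follows from the inclusion when the base points differ, and from \eqref{e.decay} when they agree. Finally, $g_1$ is $O(\eps)$-close to $f$ and sends $c_{n-1}$ to $c_n$. Hence, for $\eta$ small,
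$$d(g_1(z_{n-1}),z_n)=O(\eps)\,|v_n|.$$

\medskip
\noindent\emph{The last perturbation.}
By \eqref{e.decay}, we can take $H$ so large that the forward $g_1$-orbit $\Theta$ of $z_H$ stays in the balls $B(c_n,s_n/8)$ and in the region where $g_1$ is linear. It converges to $\Pi$ along the eigenlines, and its distance to $\Pi$ is divided by at least $10$ at each turn. So each $B_n$ contains at most one point of $\Theta$.

Let $n_*$ be the first $n\geq1$ such that $B(z_n,\sqrt\eps|v_n|)$ contains a point $z_*$ of $\Theta$. Clearly $n_*\leq H$. We use (P1) as follows:
\begin{itemize}
\item for $1\leq n<n_*$, move $g_1(z_{n-1})$ to $z_n$ inside $B(z_n,\sqrt\eps|v_n|)$;
\item move $g_1(z_{n_*-1})$ to $z_*$ inside $B_{n_*}$.
\end{itemize}
The resulting diffeomorphism $h_1$ is $O(\sqrt\eps)$-close to the identity. It is the identity near $\Pi$. It fixes the points of $P$, the point $z_0$, and the points of $\Theta\setminus\{z_*\}$. Under $h_1\circ g_1$, the orbit of $x$ reaches $z_0$, follows the $z_n$, lands on $z_*$, and converges to the sink $\Pi$.\qed

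\section{End of the proof of the Main theorem}\label{s.end}

Item 3 clearly implies item 2. Let $\cA$ be the open set of Anosov diffeomorphisms. Its elements are expansive. Two homeomorphisms which commute with an expansive map, and are uniformly closer than an expansivity constant, are equal. Since the space of homeomorphisms is separable, the centralizer is then countable \cite{Wa}. So item 2 implies item 1.

Assume now that $f\notin\cA$. We first check that $f$ is not interior to $\overline\cA$. If it were, no diffeomorphism near $f$ would have a sink or a source. On a surface, (P2) turns any non-hyperbolic periodic orbit into a sink or a source. So all periodic orbits of all nearby maps would be hyperbolic. This implies that $f$ satisfies Axiom~A and is $\Omega$-stable \cite{M2,H1}. Anosov diffeomorphisms of surfaces are transitive \cite{F1,Ne}, so $\Omega(f)$ would be homeomorphic to $S$, hence equal to $S$. Then $f$ would be Anosov, a contradiction.

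It therefore suffices to prove item 3 for a generic $f\notin\overline\cA$. We assume (G4), and the conclusion of Proposition~\ref{p.basins} for both $f$ and $f^{-1}$.

\medskip
\noindent\textbf{Case a: $f$ has a dominated splitting $TS=E\oplus F$.}
By (G4) the chain recurrent set is hyperbolic. If there were no sink and no source, every ergodic measure would have a negative exponent along $E$ and a positive one along $F$. Then $f$ would be Anosov. So Proposition~\ref{p.strip} applies to $f$ or to $f^{-1}$.

\medskip
\noindent\textbf{Case b: $f$ has no dominated splitting on $S$.}
Fix $\eps>0$. By Lemma~\ref{l.mane}, the open set of $(\eps,n)$-flexible points is non-empty for some $n$. It contains a point $p$ lying in the basin of a hyperbolic attractor $\Lambda^+$ and in the basin of a hyperbolic repeller $\Lambda^-$.

If $p$ belonged to $\Lambda^+$, the classes $\Lambda^+$ and $\Lambda^-$ would meet and thus coincide. They would then be open and closed, and $f$ would be Anosov. So $p\notin\Lambda^+$, and $p$ has a neighborhood with pairwise disjoint iterates.

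These properties of $p$ persist under small perturbations. We may thus assume that $f$ is $C^\infty$. If $\Lambda^+$ or $\Lambda^-$ is a periodic orbit, we also assume that its return map is locally linear, with eigenvalues which are either non-real, or real of distinct moduli. Lemma~\ref{l.stable} and Remark~\ref{r.linear} then give a forward tame line field near $f^n(p)$ and a backward tame line field near $p$. By flexibility, an $\eps$-chain joins them. Proposition~\ref{p.local} gives a diffeomorphism $O(\eps)$-close to $f$ which preserves a non-zero $C^1$ vector field. Since $\eps$ is arbitrary, the Main theorem is proved.\qed

\begin{rema}\label{r.regularity}
The approximating maps cannot in general be $C^2$. Consider the open set of Axiom~A surface diffeomorphisms with no cycle and no sink. On the sphere it contains Plykin's example. Let $f$ be a $C^2$ element of this set, and let $g\in C(f)$ be $C^0$-close to the identity.

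By expansivity, $g$ fixes the attractors pointwise. Let $p$ be a periodic point of an attractor. Points of the attractor accumulate on $p$ inside $W^s(p)$, so $g$ has derivative $1$ along $W^s(p)$ at $p$. The return map on $W^s(p)$ is a $C^2$ contraction of a line, hence is $C^1$-linearizable. It follows that $g$ is the identity on $W^s(p)$. These stable manifolds are dense in the surface, so $g=\mathrm{Id}$. Thus $C(f)$ is discrete, and countable.
\end{rema}

\section{Large centralizers in higher dimension}\label{s.higher}

\subsection{Morse-Smale examples}

\begin{proof}[Proof of Theorem~\ref{t.MS}]
Let $f_0$ be the time-one map of a Morse-Smale flow without closed orbits, which is linear with simple real spectrum near its sinks and sources. Choose a sink and a source whose basins meet. In the intersection, take a small closed ball $D$ whose iterates are pairwise disjoint.

Let $E_f$ be the strong stable line field on the basin of the sink, and $F_f$ the strong unstable line field on the basin of the source. On $D$ they are continuous, and they depend continuously on $f$. If $f$ is smooth, and linear near the two fixed points, they are smooth and respectively forward and backward tame, by Remark~\ref{r.linear}.

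Replace $f_0$ by $f_1=h\circ f_0$, with $h$ supported in the interior of $D$. The invariant manifolds of the saddles do not change, so $f_1$ is Morse-Smale. On $D$, the field $E$ is unchanged and $F$ is replaced by $h_*F$. Choose $h$ so that, in a small flow box where $E=\RR\partial_y$, the new field $F$ is spanned by
$$\partial_y+\sum_{j=1}^{d-1}x_j\partial_{x_j}.$$
On $\{y=0\}$, the difference of the slopes of the two fields is the identity map of a ball of $\RR^{d-1}$. By degree theory, for every $f$ in a neighborhood $\cO$ of $f_1$ there is a point $p\in\operatorname{int}D$ with $E_f(p)=F_f(p)$. The smooth maps which are linear near the two fixed points are dense in $\cO$. Proposition~\ref{p.local} applies to them, with $n=1$ and any $\eps>0$. This proves the first assertion.

If $d=3$, choose $f_0$ instead so that the two fastest eigenvalues at the sink and at the source are non-real. Now $E_f$ and $F_f$ are plane fields. Choose $h$ so that they are transverse on a closed ball $D'\subset\operatorname{int}D$, and let $\cO$ be a small neighborhood of $h\circ f_0$. For $f\in\cO$ smooth and linear near the two fixed points, the line field $E_f\cap F_f$ on $\operatorname{int}D'$ is both forward and backward tame.

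The construction in the proof of Proposition~\ref{p.local} then needs no preliminary perturbation. We can take a thin flow box around an integral arc of $E_f\cap F_f$ whose endpoints are more than $2\eps_0$ apart, with $\eps_0$ independent of $f$. We place the model so that $X$ does not vanish on this arc. Some element $g\in C(f_\delta)$ of the flow of $X_\delta$ moves a point by more than $\eps_0$.

Fix $q\in\operatorname{int}D\setminus D'$, and reduce $\eps_0$ so that $B(q,2\eps_0)\subset D$. The map $g$ is the identity on the orbit of $q$. For $n\neq0$ we get $g(f_\delta^n(q))=f_\delta^n(q)\notin D$. Hence no map $g\circ f_\delta^n$ is $\eps_0$-close to the identity.
\end{proof}

\subsection{Open questions}

\begin{rema}\label{r.three}
Franks and Robinson \cite{FR} built a diffeomorphism of a $3$-manifold which is quasi-Anosov but not Anosov. Such a map is robustly expansive \cite{M1}, so all nearby maps have countable centralizer. The statement of the Main theorem is therefore false in dimension three.
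\end{rema}

\begin{ques}
For $\dim M\geq3$, is there a dynamical description of the closure of the set of diffeomorphisms with uncountable centralizer?
\end{ques}

In dimension one, slow conjugation also produces non-abelian centralizers \cite{BFa}.

\begin{ques}
Is every non-Anosov surface diffeomorphism a $C^1$-limit of diffeomorphisms whose centralizer contains a non-abelian free group?
\end{ques}

\end{document}
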